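\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\WR}{\mathsf{WR}}
\newcommand{\bwr}{\underline{\mathsf{WR}}}
\newcommand{\uKc}{\underline{\mathsf{Kc}}}
\newcommand{\abpw}{\mathsf{abpw}}
\newcommand{\degleq}{\trianglelefteq}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\title{Sharp debordering for Kumar's model and product-plus-power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dutta, Gesmundo, Ikenmeyer, Jindal and Lysikov proved a converse of Kumar's theorem: unless a form $f$ of degree $d$ splits into linear factors, its border Kumar complexity lies between its border Waring rank $\bwr(f)$ and $d\cdot\bwr(f)$. We strengthen both inequalities. The lower bound persists, up to an additive $1$, when $f$ is multiplied by any power of a new variable, and this can gain a factor $d-1$. The upper bound drops to $(d-1)\bwr(f)+1$. The new bounds meet on power sums.

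We then improve the debordering of the associated orbit closures in two directions:

1. A degeneration of product-plus-power that is not a restriction has border Waring rank at most $d^2/2+2$. The previous bound was $O(d^5)$, and ours is optimal within a factor $2$. For a product plus $s$ powers, with $s\le 2^{d/3}$, the correct order is $sd^2$.

2. A degeneration of a sum of $r\ge1$ products and $s$ powers has an algebraic branching program of width $(s+1)d^{O(r)}$. In the previous bound, due to Dutta, Dwivedi and Saxena, the exponent is exponential in the number of summands.
\end{abstract}

\noindent{\footnotesize\emph{2020 Math.\ Subj.\ Class.}: 68Q17, 14N07, 05E05}

\section{Introduction}

Let $f$ be a complex homogeneous polynomial, or \emph{form}, of degree $d$. Its \emph{Waring rank} $\WR(f)$ is the length of a shortest expression of $f$ as a sum of $d$-th powers of linear forms. Its \emph{border Waring rank} $\bwr(f)$ is at most $r$ when $f$ is a limit of forms of Waring rank at most $r$.

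Kumar \cite{Kum20} discovered that a constant plus one product of affine linear polynomials can approximate any form. Dutta, Gesmundo, Ikenmeyer, Jindal and Lysikov \cite{DGIJL22} turned this into a complexity measure. The \emph{border Kumar complexity} $\uKc(f)$ is the least $m$ for which
\[
f=\lim_{\eps\to0}\ \alpha\Bigl(\prod_{i=1}^m(1+a_i)-1\Bigr),
\]
where the scalar $\alpha$ and the linear forms $a_i$ depend rationally on $\eps$. A nonzero product of $d$ linear forms has $\uKc(f)=d$. For all other nonzero forms they showed
\[
\max\{d,\bwr(f)\}\ \le\ \uKc(f)\ \le\ d\cdot\bwr(f).
\]
The inequality $\bwr(f)\le\uKc(f)$ is their converse of Kumar's theorem \cite[Thm.~1.1]{DGIJL22}. Our first result tightens both sides.

\begin{theorem}[Sharp converse of Kumar's theorem]\label{thm:kumar}
Suppose that $f\in\C[x_1,\ldots,x_n]_d$ is not a product of linear forms, and let $x_0$ be a new variable. For every $N\ge0$,
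\[
\max\bigl\{\bwr(f)+1,\ \bwr(x_0^Nf)-1\bigr\}\ \le\ \uKc(f)\ \le\ (d-1)\bwr(f)+1.
\]
\end{theorem}

Let $h_q(f)$ be the dimension of the span of the partial derivatives of $f$ of order $q$. The earlier converse yields $\uKc(f)\ge\max_q h_q(f)$. Padding with $x_0$ replaces this maximum by a sum.

\begin{corollary}\label{cor:powersum}
If $f$ has degree $d$ and is not a product of linear forms, then $\uKc(f)\ge h_1(f)+\cdots+h_d(f)$. For $r\ge3$ and $d\ge2$,
\[
\uKc(x_1^d+\cdots+x_r^d)=r(d-1)+1.
\]
\end{corollary}

Thus the upper and lower bounds of Theorem~\ref{thm:kumar} coincide on power sums, whose complexity the earlier bounds place only between $\max\{r,d\}$ and $rd$. At the other extreme, $\uKc(f)/\bwr(f)$ tends to $1$ for general forms of fixed degree in many variables, see Proposition~\ref{pro:general}. So in no degree does $\uKc(f)\ge c\cdot\bwr(f)$ hold with a constant $c>1$, and a stronger converse needs a finer invariant such as $\bwr(x_0^Nf)$.

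\subsection{Debordering the product-plus-power model}

We write $f\le g$ if $f$ arises from $g$ by substituting linear forms for the variables, and $f\degleq g$ if $f$ is a limit of such forms. In the first case $f$ is a \emph{restriction} of $g$, and in the second a \emph{degeneration}. Following \cite{DGIJL22}, put
\[
P^{[d]}_{r,s}=\sum_{i=1}^r\prod_{j=1}^d x_{ij}+\sum_{j=1}^s y_j^d.
\]
The \emph{product-plus-power} polynomial $P^{[d]}_{1,1}$ is the homogeneous counterpart of Kumar's model.

To \emph{deborder} a model is to bound the cost of its limits in a model without limits. Our target is the \emph{algebraic branching program width} $\abpw(f)$. It is the least $w$ such that $f$ is an entry of a product of $d$ matrices of size $w\times w$ whose entries are linear forms. Since $\abpw(f)\le\bwr(f)$ \cite{For16,BDI21}, a bound on border Waring rank is a refined debordering result.

By \cite[Thm.~1.3]{DGIJL22}, a degeneration of $P^{[d]}_{1,1}$ is either a restriction or has border Waring rank $O(d^5)$. We determine the correct exponent.

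\begin{theorem}[Optimal debordering of product-plus-power]\label{thm:onepower}
Let $d\ge3$ and $f\degleq P^{[d]}_{1,1}$. Then $\abpw(f)\le d+1$, and
\begin{enumerate}
\item[(i)] either $f\le P^{[d]}_{1,1}$,
\item[(ii)] or $\bwr(f)\le d\lfloor d/2\rfloor+2$.
\end{enumerate}
For every $d\ge4$, some $f\degleq P^{[d]}_{1,1}$ violates \textup{(i)} and has $\bwr(f)\ge\lfloor d^2/4\rfloor+2$.
\end{theorem}

\subsection{More powers and more products}

Two related models are debordered in \cite[Sec.~3.1]{DGIJL22}. For $P^{[d]}_{1,2}$ the bound there is $O(d^8)$. The class $RB_k$ of \emph{restricted binomials} consists of the forms $\ell_1\cdots\ell_d+\ell'_1\cdots\ell'_d$ in which the $\ell'_i$ span a space of dimension at most $k$. For its closure $\overline{RB}_k$ the bound there is $O(d^{3k+2})$. We obtain the right order in both cases, and we allow any number of powers.

\begin{theorem}[Debordering product-plus-powers]\label{thm:manypowers}
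Let $f$ be a form of degree $d\ge3$, and let $s,k\ge1$.
\begin{enumerate}
\item[(a)] If $f\degleq P^{[d]}_{1,s}$, then either $f=\ell_1\cdots\ell_d+g$ with linear forms $\ell_i$ and $\bwr(g)\le s$, or $\bwr(f)\le s(d^2+d+2)$.
\item[(b)] If $f\in\overline{RB}_k$, then either $f\in RB_k$, or $\bwr(f)\le\binom{d+k-1}{k-1}(d^2+d+2)=O(d^{k+1})$.
\end{enumerate}
For $d\ge9$, the bound in \textup{(a)} is optimal up to an absolute constant whenever $s\le2^{d/3}$. The exponent $k+1$ in \textup{(b)} is optimal for every fixed $k$.
\end{theorem}

With two or more products, border Waring rank is no longer a suitable target. Indeed, $\sum_i y_i\prod_{j\ne i}x_j$ is a degeneration of $P^{[d]}_{2,0}$ and has exponential border Waring rank. Branching programs remain small.

\begin{theorem}[Debordering sums of products]\label{thm:manyproducts}
If $f\degleq P^{[d]}_{r,s}$, then
\[
\abpw(f)\le(r+3)(s+1)(d+1)^{4r+6}.
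\]
In particular, a limit of sums of $r\ge1$ products of at most $d$ affine linear polynomials has an algebraic branching program with $(d+1)^{O(r)}$ vertices.
\end{theorem}

Dutta, Dwivedi and Saxena \cite{DDS21} proved that a limit of depth-$3$ circuits of size $S$ and top fan-in $r$ has a branching program of size $S^{2^{O(r)}}$. Theorem~\ref{thm:manyproducts} lowers this to $S^{O(r)}$, which is quasipolynomial when $r$ is polylogarithmic in $S$.

We do not determine the leading constant in Theorem~\ref{thm:onepower}, which lies between $1/4$ and $1/2$. We also do not claim that the exponent in Theorem~\ref{thm:manyproducts} is optimal.

\subsection{Related work and context}

The closest work is \cite{DGIJL22}. The models, the distinction between convergent and divergent summands, and the passage to power sums in the limit all come from there. Our Lemma~\ref{lem:log} is a generating function version of their border Newton identities. Their multiplicity obstructions are not addressed here. Kumar's upper bound rests on a construction of Shpilka \cite{Shp02} with roots of unity, which we reuse in Proposition~\ref{pro:general}. For the sharp upper bound we replace it by points on a rational curve.

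Logarithmic derivatives and power series expansions were brought to debordering in \cite{DDS21}. That proof removes one product at a time by dividing and differentiating with respect to a variable, and each round increases the size polynomially. For Theorem~\ref{thm:manypowers} we differentiate with respect to the approximation parameter instead. For Theorem~\ref{thm:manyproducts} we treat all products at once, through the minors of a Jacobian matrix. Such minors, and their expansion for products of linear forms, were used for identity testing of exact circuits in \cite{BMS13,ASSS16}. Our addition is to take their limits, which gives a differential equation for $f$ that a branching program can solve. Derivations also drive the recent hitting sets of \cite{BLM26}, which are not used here.

Bounding Waring rank by border Waring rank is a complementary problem. The bound $\WR(f)\le d\cdot4^r$ of \cite{DGIJL24}, where $r=\bwr(f)$, was improved to $d\cdot r^{O(\sqrt r)}$ in \cite{Shp25}. See \cite{DL25} for a survey of debordering.

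\section{Kumar's complexity and padded border Waring rank}\label{sec:kumar}

In this section we prove Theorem~\ref{thm:kumar} and Corollary~\ref{cor:powersum}. We begin with conventions for the whole paper.

A polynomial $F$ over $\C(\eps)$ is \emph{regular} if none of its coefficients has a pole at $\eps=0$. We write $F\simeq f$ if $F$ is regular and $F|_{\eps=0}=f$. Limits of this kind exhaust the Zariski closure of the image of a polynomial map \cite[Sec.~20.6]{BCS97}. Hence the conditions $\bwr(f)\le r$, $\uKc(f)\le m$ and $f\degleq g$ are Zariski closed in $f$. They are also preserved by linear substitutions. A rank bound for a polynomial over $\C(\eps)$ is meant for all small complex $\eps\ne0$.

We use the following standard facts. For the first three see \cite{IK99,Lan17}.
\begin{enumerate}
\item[(F1)] Border Waring rank is subadditive and does not grow under partial derivatives, and $h_q(f)\le\bwr(f)$. If $f$ and $g$ use disjoint variables, then $h_q(fg)=\sum_jh_j(f)h_{q-j}(g)$.
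\item[(F2)] The $e$-th powers of linear forms span the forms of degree $e$, so a form of degree $e$ in $k$ linear forms has Waring rank at most $\binom{e+k-1}{k-1}$. A general binary form of degree $e$ has Waring rank $\lfloor e/2\rfloor+1$. For linear forms $\ell,m$ we have $\bwr(\ell m^e)\le2$, and hence $\bwr(\ell g)\le2\,\bwr(g)$ for every form $g$.
\item[(F3)] The products of $m$ linear forms are a closed set, and so are the products of $m$ affine linear polynomials.
\item[(F4)] (Nisan \cite{Nis91}) Let $V$ be the space of linear forms. Suppose that a tensor in $V^{\otimes d}$ has rank at most $w$ as a matrix in $V^{\otimes q}\otimes V^{\otimes(d-q)}$, for all $0<q<d$. Then the form obtained by letting the variables commute has $\abpw\le w$. In particular, $\abpw(f)\le\bwr(f)$.
\end{enumerate}

For a tuple $A=(a_1,\ldots,a_m)$ of linear forms, put $p_j(A)=a_1^j+\cdots+a_m^j$. The next two lemmas both come from the identity
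\begin{equation}\label{eq:log}
\log\prod_{i=1}^m(1+a_i)=\sum_{j\ge1}\frac{(-1)^{j-1}}{j}\,p_j(A).
\end{equation}

\begin{lemma}\label{lem:log}
Let $\alpha\in\C(\eps)$ have a pole at $0$. Suppose that $\alpha\bigl(\prod_i(1+a_i)-1\bigr)\simeq\sum_{j\ge1}f_j$, where $f_j$ is a form of degree $j$. Then $\alpha\,p_j(A)\simeq(-1)^{j-1}jf_j$ for all $j\ge1$, and $a_i\simeq0$ for all $i$.
\end{lemma}
\begin{proof}
Put $F=\alpha(\prod_i(1+a_i)-1)$. It is regular and has no constant term. Multiplying \eqref{eq:log} by $\alpha$ gives
\[
\sum_{j\ge1}\frac{(-1)^{j-1}}{j}\,\alpha\,p_j(A)=\alpha\log(1+F/\alpha)=F-\frac{F^2}{2\alpha}+\frac{F^3}{3\alpha^2}-\cdots.
\]
Finitely many terms on the right contribute to each degree, and all except the first tend to $0$. This proves the first claim. Since $F/\alpha\simeq0$, at every point $v$ the monic polynomial $\prod_i(t+a_i(v))$ tends to $t^m$. Its roots therefore tend to $0$.
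\end{proof}

\begin{lemma}\label{lem:design}
If $A$ is an $m$-tuple of complex linear forms with $p_1(A)=\cdots=p_{d-1}(A)=0$, then $\uKc(p_d(A))\le m$.
\end{lemma}
\begin{proof}
By \eqref{eq:log}, $\prod_i(1+\eps a_i)=1+\frac{(-1)^{d-1}}{d}\eps^dp_d(A)+O(\eps^{d+1})$.
\end{proof}

\begin{proposition}[Lower bound]\label{pro:lower}
Suppose that $f$ is not a product of linear forms, and let $m=\uKc(f)$. Then $\bwr(x_0^Nf)\le m+1$ for all $N\ge0$, and $\bwr(f)\le m-1$.
\end{proposition}
\begin{proof}
Let $d=\deg f\ge2$ and write $\alpha(\prod_{i=1}^m(1+a_i)-1)\simeq f$. If $\alpha$ were regular, then $f+\alpha(0)$ would be a product of affine linear polynomials by (F3). Its top degree part $f$ would then be a product of linear forms. So $\alpha$ has a pole. By Lemma~\ref{lem:log}, $\alpha p_d(A)\simeq(-1)^{d-1}d\,f$, and $\alpha p_j(A)\simeq0$ for all other $j\ge1$. With $D=N+d$ we obtain
\begin{equation}\label{eq:padded}
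\alpha\Bigl(\sum_{i=1}^m(x_0+a_i)^D-mx_0^D\Bigr)=\sum_{j=1}^D\binom Djx_0^{D-j}\,\alpha\,p_j(A)\ \simeq\ (-1)^{d-1}d\binom Dd\,x_0^Nf.
\end{equation}
The left side is a combination of $m+1$ powers, which proves the first claim.

For the second, take $N=0$ and choose $\lambda\in\C$ with $(1+\lambda)^d=m\lambda^d$. Substitute $x_0=\lambda a_m$ in \eqref{eq:padded}. Since $a_m\simeq0$, the limit is unchanged. The summand with $i=m$ cancels against $mx_0^d$, and $m-1$ powers remain.
\end{proof}

\begin{proposition}[Upper bound]\label{pro:upper}
Every nonzero form $f$ of degree $d\ge2$ satisfies $\uKc(f)\le(d-1)\bwr(f)+1$.
\end{proposition}
\begin{proof}
Let $r=\bwr(f)$ and $m=r(d-1)+1$. Pick distinct $c_1,\ldots,c_r\in\C$. Let $Q(t)$ be a polynomial with
\[
Q'(t)=\prod_{i=1}^r(t-c_i)^{d-1},
\]
where the constant of integration is chosen so that $Q(c_i)\ne0$ for all $i$. Let $t_1,\ldots,t_m$ be the roots of $Q$, and put
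\[
a(t)=\sum_{i=1}^r\frac{x_i}{t-c_i},\qquad A=(a(t_1),\ldots,a(t_m)).
\]
For $j\ge1$ the rational function $a(t)^jQ'(t)/Q(t)$ is $O(t^{-2})$ at infinity, so its residues at the finite poles add up to zero. The residues at the roots of $Q$ add up to $p_j(A)$. The only other possible poles are the $c_i$, where $Q'$ vanishes to order $d-1$. For $j<d$ there is no pole at $c_i$, so $p_j(A)=0$. For $j=d$ the pole is simple, and
\[
p_d(A)=-\sum_{i=1}^r\frac{\prod_{k\ne i}(c_i-c_k)^{d-1}}{Q(c_i)}\,x_i^d.
\]
All $r$ coefficients are nonzero, so $f\degleq p_d(A)$. Lemma~\ref{lem:design} now gives $\uKc(f)\le m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kumar} and Corollary~\ref{cor:powersum}]
The theorem combines Propositions~\ref{pro:lower} and~\ref{pro:upper}. Taking $N=d$ and using (F1),
\[
\uKc(f)+1\ \ge\ \bwr(x_0^df)\ \ge\ h_d(x_0^df)\ =\ 1+h_1(f)+\cdots+h_d(f).
\]
For $r\ge3$ the power sum defines a smooth projective hypersurface of positive dimension, so it is irreducible. It has $h_1=\cdots=h_{d-1}=r$ and $h_d=1$, and its border Waring rank is $r$. Both bounds therefore equal $r(d-1)+1$.
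\end{proof}

\subsection{General forms}

For power sums the ratio $\uKc/\bwr$ is close to $d-1$. We now show that it can also be close to $1$.

\begin{proposition}\label{pro:general}
Fix $d\ge2$. A general $f\in\C[x_1,\ldots,x_n]_d$ satisfies $\uKc(f)\le(1+O(1/n))\,\bwr(f)$.
\end{proposition}
\begin{proof}
Let $V$ be the space of linear forms and $r$ the border Waring rank of a general form. Counting dimensions gives $r=\Omega(n^{d-1})$. So it suffices to prove $\uKc(f)\le r+O(n^{d-2})$ for all $f$.

Consider the map $\pi(A)=(p_1(A),\ldots,p_d(A))$ on tuples of a given length. A linear functional on its target corresponds to a polynomial $g$ on $V$ of degree at most $d$ without constant term, and it sends $\pi(A)$ to $\sum_{a\in A}g(a)$. Hence $\pi$ is a submersion at $A$ if and only if $g=0$ is the only such polynomial with $\nabla g(a)=0$ for all $a\in A$. This property survives when entries are appended to $A$.

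The map $p_d$ is dominant on $r$-tuples, so it is a submersion at some $r$-tuple $A_1$. Thus no nonzero form of degree $d$ on $V$ has vanishing gradient on all of $A_1$. Let $A_2$ consist of $\binom{n+d-2}{d-2}$ points on which no nonzero polynomial of degree at most $d-2$ vanishes. Consider the linear system in $g$
\[
\lambda^{1-d}\,\nabla g(\lambda a)=0\quad(a\in A_1),\qquad\nabla g(a)=0\quad(a\in A_2).
\]
As $\lambda\to\infty$, the first equations tend to $\nabla g_d(a)=0$, where $g_d$ is the degree $d$ part of $g$. The limit system forces first $g_d=0$ and then $g=0$. By semicontinuity of rank, $\pi$ is a submersion at $A=(\lambda A_1,A_2)$ for large $\lambda$.

Now, for $j=1,\ldots,d-1$ in turn, write $-p_j(A)/j$ as a sum of powers $b^j$. For each $b$, append to $A$ the $j$ forms $\zeta b$ with $\zeta^j=1$. This makes $p_j(A)$ zero and does not change $p_i(A)$ for $i<j$. It takes $O(n^{j-1})$ new entries. Indeed, a basis of $(j-1)$-th powers shows that every form of degree $j$ is a sum of $O(n^{j-1})$ terms $\ell m^{j-1}$, each of Waring rank at most $j+1$.

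The final tuple has length $r+O(n^{d-2})$. The map $\pi$ is a submersion there, with value $(0,\ldots,0,f_0)$ for some $f_0$. So the image of $\pi$ contains $(0,\ldots,0,f)$ for all $f$ near $f_0$. Lemma~\ref{lem:design} proves the bound for these $f$, and Zariski closedness extends it to all $f$.
\end{proof}

\section{Product-plus-powers: debordering and lower bounds}\label{sec:powers}

In this section we prove Theorems~\ref{thm:onepower} and~\ref{thm:manypowers}. The upper bounds are in Sections~\ref{subsec:one} and~\ref{subsec:many}. One family of examples, in Section~\ref{subsec:lb}, gives all the matching lower bounds.

\subsection{Debordering: one power}\label{subsec:one}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:onepower}]
Write $\ell_1\cdots\ell_d+\ell_0^d\simeq f$. If $\ell_0$ is regular, then so is the product. In that case $f\le P^{[d]}_{1,1}$ by (F3), and $\abpw(f)\le2$.

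Otherwise $\ell_0=\eps^{-M}L$, where $M\ge1$ and $L$ is regular and nonzero at $\eps=0$. Name the variables $x_0,\ldots,x_n$. Apply a linear change of variables that is regular, is invertible at $\eps=0$, and turns $L$ into $x_0$. This changes $f$ only by an invertible linear substitution. The coefficient $\alpha$ of $x_0^d$ in $\ell_1\cdots\ell_d$ now has a pole. In particular $\alpha\ne0$, so
\[
\ell_1\cdots\ell_d=\alpha\prod_{i=1}^d(x_0+a_i)
\]
with linear forms $a_i$ free of $x_0$. Write $f=\sum_{j=0}^dx_0^{d-j}f_j$ with $f_j$ free of $x_0$. Setting $x_0=1$ and dropping constant terms gives $\alpha(\prod_i(1+a_i)-1)\simeq f_1+\cdots+f_d$. By Lemma~\ref{lem:log},
\begin{equation}\label{eq:binary}
f_0x_0^d+\alpha\sum_{i=1}^dB(x_0,a_i)\simeq f,\qquad\text{where}\quad B(x_0,y)=\sum_{j=1}^d\frac{(-1)^{j-1}}{j}\,x_0^{d-j}y^j.
\end{equation}

The binary forms of the shape
\[
x_0^{d-1}(\beta x_0+\gamma y)+\sum_{u=1}^{\lfloor d/2\rfloor}(\beta_ux_0+\gamma_uy)^d
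\]
are dense in $\C[x_0,y]_d$. To see this, apply $\partial_y^2$. Its kernel consists of the possible first summands, and by (F2) a general binary form of degree $d-2$ is a sum of $\lfloor d/2\rfloor$ powers.

If $B$ is replaced by a form of this shape, the left side of \eqref{eq:binary} becomes a combination of $d\lfloor d/2\rfloor$ powers and one term $x_0^{d-1}\ell$. Its border Waring rank is then at most $d\lfloor d/2\rfloor+2$. For fixed $\eps$ this bound is a closed condition on the binary form, so it holds for $B$ itself. Letting $\eps\to0$ proves (ii).

For the width, lift the left side of \eqref{eq:binary} to the tensor
\[
f_0\,x_0^{\otimes d}+\sum_{j=1}^d\frac{(-1)^{j-1}}{j}\,x_0^{\otimes(d-j)}\otimes\alpha\sum_{i=1}^da_i^{\otimes j}.
\]
The symmetric tensor $\alpha\sum_ia_i^{\otimes j}$ corresponds to $\alpha p_j(A)$, so it converges. The whole tensor therefore converges to a lift of $f$. Cut it after $q$ factors. Each term either begins with $x_0^{\otimes q}$ or ends with one of the $d$ tensors $a_i^{\otimes(d-q)}$. The resulting matrix has rank at most $d+1$, and so does its limit. Now apply (F4).
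\end{proof}

\subsection{Debordering: many powers}\label{subsec:many}

The idea is to remove a divergent product with a first order differential operator in $\eps$. The operator kills the product, rescales the limit, and increases the rank of the other summand only moderately.

\begin{proposition}[Removing a product]\label{pro:remove}
Let $T=\ell_1\cdots\ell_d$ and $W=\sum_{j=1}^sw_jm_j^d$, with linear forms $\ell_i,m_j$ and scalars $w_j$ over $\C(\eps)$. If $T+W\simeq f$ and $T$ is not regular, then $\bwr(f)\le s(d^2+d+2)$.
\end{proposition}
\begin{proof}
Write $T=\eps^{-M}L_1\cdots L_d$, where each $L_i$ is regular and nonzero at $\eps=0$. Then $M\ge1$. Choose complex vectors $v_i$ such that $L_i(v_i)$ is nonzero at $\eps=0$, and define
\[
\delta_i(g)=\frac1{L_i(\x)}\Bigl(g(\x)-g\Bigl(\x-\frac{L_i(\x)}{L_i(v_i)}\,v_i\Bigr)\Bigr).
\]
The operator $\delta_i$ is $\C(\eps)$-linear. By Taylor's formula it maps polynomials to polynomials, and regular ones to regular ones. Since $L_i$ vanishes at the shifted argument, $\delta_i(L_ig)=g$. Put
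\[
\theta=\eps\frac{\partial}{\partial\eps},\qquad\Theta(g)=\theta g+Mg-\sum_{i=1}^d(\theta L_i)\,\delta_i(g).
\]
The product rule gives $\theta T=-MT+\sum_i(\theta L_i)\,T/L_i$, so $\Theta(T)=0$. If $g$ is regular, then $\theta g\simeq0$. Applying this to $T+W$ and to the $L_i$, we get
\[
\Theta(W)=\Theta(T+W)\simeq Mf.
\]

It remains to bound the border Waring rank of $\Theta(wm^d)$ for a single summand of $W$. The part $\theta(wm^d)+Mwm^d$ is $m^{d-1}$ times a linear form, so it contributes at most $2$. Moreover,
\[
\delta_i(m^d)=\frac{m^d-(m-cL_i)^d}{L_i},\qquad c=\frac{m(v_i)}{L_i(v_i)},
\]
is a binary form of degree $d-1$ in $m$ and $L_i$. By (F2) its border Waring rank is at most $\lceil d/2\rceil$, and multiplication by the linear form $\theta L_i$ at most doubles this. Hence
\[
\bwr(\Theta(wm^d))\le2+2d\lceil d/2\rceil\le d^2+d+2.
\]
Summing over the $s$ summands and letting $\eps\to0$ completes the proof, because $M\ne0$.
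\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:manypowers}]
In both parts write $T+W\simeq f$, where $T$ is the unrestricted product. If $T$ is regular, then so is $W$. Taking the two limits separately gives the first alternative, since the conditions on $T$ and on $W$ are closed.

Suppose that $T$ is not regular. Part (a) is then Proposition~\ref{pro:remove}. In part (b), $W$ is a form of degree $d$ in at most $k$ linear forms over $\C(\eps)$. It is therefore a $\C(\eps)$-linear combination of $\binom{d+k-1}{k-1}$ powers, and Proposition~\ref{pro:remove} applies again.
\end{proof}

\subsection{Lower bounds}\label{subsec:lb}

Let $e\ge4$ and $a(t)=x_1t+\cdots+x_et^e$. Writing $[t^e]$ for the coefficient of $t^e$, define
\[
G_e=x_0^e\,[t^e]\log\Bigl(1+\frac{a(t)}{x_0}\Bigr)=\sum_{j=1}^e\frac{(-1)^{j-1}}{j}\,x_0^{e-j}\,[t^e]\,a(t)^j.
\]
Up to a scalar, $G_e$ is the homogenized Girard--Waring formula, which expresses a power sum in elementary symmetric polynomials. If $x_i$ is given weight $i$, then every monomial of $G_e$ has weight $e$.

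Summing over the $e$-th roots of unity gives $\sum_\zeta\log(1+a(\zeta\eps)/x_0)=e\,\eps^eG_e/x_0^e+O(\eps^{2e})$. Exponentiating,
\begin{equation}\label{eq:girard}
\frac1{e\,\eps^e}\Bigl(\prod_{\zeta^e=1}\bigl(x_0+a(\zeta\eps)\bigr)-x_0^e\Bigr)\simeq G_e.
\end{equation}

\begin{lemma}\label{lem:catalecticant}
For $0<q<e$ we have $h_q(G_e)\ge q(e-q)+2$.
\end{lemma}
\begin{proof}
Give $\partial_i=\partial/\partial x_i$ weight $i$. Let $D$ be a monomial of degree $e$ in the $\partial_i$ with exactly $j$ factors different from $\partial_0$. Then $DG_e=0$ unless $D$ has weight $e$. In that case the multinomial theorem gives
\[
DG_e=\gamma_j:=(-1)^{j-1}(j-1)!\,(e-j)!.
\]
The number $h_q(G_e)$ is the rank of the matrix $(DD'G_e)$, where $D$ and $D'$ run over the monomials of degree $q$ and $e-q$. This matrix is block diagonal, with one block for each weight $w$ of $D$. The blocks with $w=0$ and $w=e$ contain the entry $\gamma_1\ne0$.

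For $0<w<e$ put $n_w=\min\{w,e-w,q,e-q\}$. The rows and columns
\[
\partial_0^{\,q-i}\partial_1^{\,i-1}\partial_{w-i+1}\qquad\text{and}\qquad\partial_0^{\,e-q-j}\partial_1^{\,j-1}\partial_{e-w-j+1}\qquad(1\le i,j\le n_w)
\]
give the submatrix $(\gamma_{i+j})$ of block $w$. Since $2\le i+j\le e$, the beta integral yields
\[
(-1)^{i+j-1}\gamma_{i+j}=e!\int_0^1\Bigl(\frac u{1-u}\Bigr)^i\Bigl(\frac u{1-u}\Bigr)^j\,\frac{(1-u)^e}{u}\,\mathrm{d}u.
\]
Up to the signs of its rows and columns, the submatrix is thus a Gram matrix of linearly independent functions. So it is invertible. Finally, with $q'=\min\{q,e-q\}$,
\[
\sum_{w=1}^{e-1}n_w=\sum_{i=1}^{q'}(e-2i+1)=q(e-q).\qedhere
\]
\end{proof}

We must also exclude the first alternative in each theorem. Let $\mathcal X$ be either the class of all forms with $\bwr\le s$ or the class of all forms with $h_1\le k$. The second class consists of the forms that can be written in at most $k$ linear forms. Both classes are closed under limits, scaling, linear substitutions and partial derivatives.

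\begin{lemma}\label{lem:exclude}
Let $\mu$ be a monomial in new variables such that $\mu\,x_0^{e-2}x_1\notin\mathcal X$. Then $\mu G_e$ is not the sum of a product of linear forms and an element of $\mathcal X$.
\end{lemma}
\begin{proof}
For $j<e$ we have $\partial_{e-j}G_e=x_0^e\,[t^j]\,(x_0+a(t))^{-1}$. In particular,
\[
\partial_{e-1}G_e=-x_0^{e-2}x_1,\qquad\partial_{e-2}G_e=-x_0^{e-2}x_2+x_0^{e-3}x_1^2.
\]
Suppose that $f:=\mu G_e=\Pi+g$, where $\Pi$ is a product of linear forms and $g\in\mathcal X$. If $\Pi$ involves none of $x_1,\ldots,x_e$, then $\partial_{e-1}g=-\mu\,x_0^{e-2}x_1$, a contradiction.

Otherwise $\Pi$ has a factor $x_i-\ell$, where $i\ge1$ and $\ell$ is free of $x_i,\ldots,x_e$. Then $f|_{x_i=\ell}=g|_{x_i=\ell}\in\mathcal X$. In this form substitute $\tau^ux_u$ for each $x_u$, leave the other variables alone, and divide by $\tau^e$. All variables of $\ell$ have weight below $i$, so as $\tau\to\infty$ the result tends to $f|_{x_i=0}$. Hence $f|_{x_i=0}\in\mathcal X$.

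If $i\notin\{1,e-1\}$, applying $\partial_{e-1}$ gives $\mu\,x_0^{e-2}x_1\in\mathcal X$. If $i\in\{1,e-1\}$, then $i\notin\{2,e-2\}$ because $e\ge4$. Applying $\partial_{e-2}$ and setting $x_1=0$ then gives $\mu\,x_0^{e-2}x_2\in\mathcal X$. Both conclusions contradict the hypothesis.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:onepower} and~\ref{thm:manypowers}]
For Theorem~\ref{thm:onepower} take $f=G_d$. By \eqref{eq:girard}, $f\degleq P^{[d]}_{1,1}$. Lemma~\ref{lem:exclude} with $\mu=1$ and $s=1$ shows that $f$ is not a restriction. Lemma~\ref{lem:catalecticant} with $q=\lfloor d/2\rfloor$ gives $\bwr(f)\ge\lfloor d^2/4\rfloor+2$.

For Theorem~\ref{thm:manypowers} let $d\ge9$ and take $f=\mu G_e$, where $\mu$ is a monomial of degree $d-e\le d/3$ in new variables. By \eqref{eq:girard}, $f$ is a limit of sums of a product and a multiple of $\mu x_0^e$. Put $q=\lfloor d/2\rfloor$. For $0\le j\le\deg\mu$ we have $q-j\ge(d-3)/6\ge d/9$ and $e-(q-j)\ge d/6$. Hence (F1) and Lemma~\ref{lem:catalecticant} give
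\begin{equation}\label{eq:divisors}
\bwr(f)\ \ge\ \sum_jh_j(\mu)\,h_{q-j}(G_e)\ \ge\ \frac{d^2}{54}\sum_jh_j(\mu).
\end{equation}
The last sum is the number of monomials dividing $\mu$.

For (a), let $b=\lfloor\log_2s\rfloor\le d/3$ and $\mu=y_1\cdots y_b$. By (F2), $\bwr(\mu x_0^e)\le2^b\le s$, so $f\degleq P^{[d]}_{1,s}$. Since $e-2\ge b+1$, (F1) gives $h_{b+1}(\mu\,x_0^{e-2}x_1)=2^{b+1}>s$. So Lemma~\ref{lem:exclude} rules out the first alternative. By \eqref{eq:divisors}, $\bwr(f)\ge sd^2/108$.

For (b), let $d\ge3k$, $c=\lfloor d/(3k)\rfloor$ and $\mu=(y_1\cdots y_{k-1})^c$. The monomial $\mu x_0^e$ has $k$ variables, so $f\in\overline{RB}_k$. The monomial $\mu\,x_0^{e-2}x_1$ has $h_1=k+1$, so $f\notin RB_k$ by Lemma~\ref{lem:exclude}. By \eqref{eq:divisors}, $\bwr(f)\ge\frac{d^2}{54}\bigl(\frac d{3k}\bigr)^{k-1}$.
\end{proof}

\section{Debordering sums of products}\label{sec:products}

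In this section we prove Theorem~\ref{thm:manyproducts}. We first show that a degeneration of $P^{[d]}_{r,s}$ satisfies a linear differential equation whose coefficients have small border Waring rank. This equation determines the polynomial from its values on an affine subspace of dimension at most $r+1$. We then solve it with a branching program. Throughout, put
\[
\rho=(s+1)(d+1)^{2r+1}.
\]

\subsection{A differential equation}

\begin{proposition}\label{pro:pde}
Let $f\in\C[x_1,\ldots,x_n]_d$ be nonzero, with $f\degleq P^{[d]}_{r,s}$. There are a point $p\in\C^n$, a splitting $\x=(\y,\z)$ of the variables with $\y=(y_1,\ldots,y_k)$ and $k\le r+1$, and power series $\Delta,N_1,\ldots,N_k\in\C[[\x]]$ with the following properties.
\begin{enumerate}
\item[(i)] The polynomial $g(\x)=f(p+\x)$ satisfies
\begin{equation}\label{eq:pde}
\Delta\sum_jz_j\frac{\partial g}{\partial z_j}=\sum_{i=1}^kN_i\frac{\partial g}{\partial y_i}.
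\end{equation}
\item[(ii)] $\Delta(0)=1$, and $N_i(\y,0)=0$ for all $i$.
\item[(iii)] The homogeneous parts of $\Delta,N_1,\ldots,N_k$ of degrees $1,\ldots,d$ have border Waring rank at most $\rho$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $F=T_1+\cdots+T_r+W\simeq f$, where each $T_i$ is a product of $d$ linear forms and $W=\sum_{j=1}^sm_j^d$. Omit the products that are zero. Write the others as $T_i=\eps^{M_i}\prod_{j=1}^dL_{ij}$, where each $L_{ij}$ is regular and nonzero at $\eps=0$. The gradient $\nabla F\ne0$ is a $\C(\eps,\x)$-linear combination of the row vectors
\begin{equation}\label{eq:rows}
\frac{\nabla T_i}{T_i}=\sum_{j=1}^d\frac{\nabla L_{ij}}{L_{ij}},\qquad\nabla W=d\sum_{j=1}^sm_j^{d-1}\nabla m_j.
\end{equation}
Select a basis of their span from among these vectors. Let $J$ be the $k\times n$ matrix with these rows, so that $1\le k\le r+1$.

\smallskip\noindent\textbf{Normalization.} Every maximal minor of $J$ has the form $\Omega/\Lambda$, with $\Lambda=\prod_{i,j}L_{ij}$ and $\Omega\in\C(\eps)[\x]$. Multiply the first row of $J$ by a power of $\eps$ so that all these numerators are regular and one of them, $\Omega_0$, is nonzero at $\eps=0$. Reorder the variables so that $\Omega_0$ belongs to the first $k$ columns. Call the first $k$ variables $\y$ and the others $\z$.

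Choose $p$ such that $\Lambda\Omega_0$ is nonzero at $\eps=0$, $\x=p$. Replace $\x$ by $p+\x$ in $J$ and in $F$, and expand in powers of $\x$. Since $\Lambda(p)$ is nonzero at $\eps=0$, all maximal minors become power series with regular coefficients.

\smallskip\noindent\textbf{The equation.} Let $J_1,\ldots,J_n$ be the columns of $J$, and put $v=\sum_jz_jJ_{k+j}$. Let $\widetilde\Delta=\det(J_1,\ldots,J_k)$, and let $\widetilde N_i$ be the same determinant with $J_i$ replaced by $v$. Cramer's rule gives $\widetilde\Delta\,v=\sum_i\widetilde N_iJ_i$. The vector $\nabla F$ lies in the row span of $J$, so its entries satisfy every linear relation among the columns of $J$. Therefore
\[
\widetilde\Delta\sum_jz_j\frac{\partial F}{\partial z_j}=\sum_{i=1}^k\widetilde N_i\frac{\partial F}{\partial y_i}.
\]
Each $\widetilde N_i$ is a combination of maximal minors with coefficients $\pm z_j$. So it has regular coefficients and vanishes at $\z=0$. We may thus let $\eps\to0$ coefficientwise. The limit of $\widetilde\Delta$ has a nonzero constant term by the choice of $p$. Dividing by this constant gives (i) and (ii).

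\smallskip\noindent\textbf{The rank bound.} By \eqref{eq:rows}, each row of $J$ is a sum of terms $\varphi(u)\nabla u$, where $u$ is a linear form and $\varphi$ is a power series in one variable, both over $\C(\eps)$. A row coming from a product has $d$ such terms, and the row $\nabla W$ has $s$.

Expand $\widetilde\Delta$ and $\widetilde N_i$ multilinearly in the rows. Each becomes a sum of at most $(s+1)d^r$ terms
\[
\varphi_1(u_1)\cdots\varphi_k(u_k)\cdot\lambda,
\]
where $\lambda$ is a scalar in the case of $\widetilde\Delta$ and a linear form in $\z$ in the case of $\widetilde N_i$. A homogeneous part of such a term is a form in at most $r+2$ linear forms. If its degree is at most $d$, then by (F2) its Waring rank is at most $\binom{d+r+1}{r+1}\le(d+1)^{r+1}$. Summing over the terms and passing to the limit proves (iii).
\end{proof}

\subsection{Solving the equation with a branching program}

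We use branching programs in graph form. These are acyclic directed graphs whose edges are labelled by constants or linear forms. A vertex computes the sum, over all paths from the source to it, of the product of the labels on the path.

If such a graph with $w$ vertices computes a form $f$ of degree $d$, then $\abpw(f)\le w$. Indeed, let $C$ and $X$ be the adjacency matrices of the constant and of the linear labels. Then $f$ is an entry of $(I-C-X)^{-1}$, and the degree $d$ part of this matrix is $((I-C)^{-1}X)^d(I-C)^{-1}$.

\begin{proof}[Proof of Theorem~\ref{thm:manyproducts}]
Assume $f\ne0$ and apply Proposition~\ref{pro:pde}. Expand
\[
g=\sum_{|\gamma|+t\le d}\y^\gamma g_{\gamma,t},\qquad\Delta=\sum_{\beta,u}\y^\beta\Delta_{\beta,u},\qquad N_i=\sum_{\beta,u}\y^\beta N_{i,\beta,u}.
\]
Here $\beta,\gamma\in\mathbb N^k$, and each coefficient is a form in $\z$ whose degree is its last index. We have $\Delta_{0,0}=1$ and $N_{i,\beta,0}=0$.

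Suppose $u\ge1$ and $|\beta|+u\le d$. Up to a scalar, $\Delta_{\beta,u}$ arises from the degree $|\beta|+u$ part of $\Delta$ by differentiating in $\y$ and setting $\y=0$. By Proposition~\ref{pro:pde}(iii), (F1) and (F4), it has width at most $\rho$. So it has a branching program with at most $d\rho$ inner vertices. The same holds for $N_{i,\beta,u}$. The coefficients with $u=0$ are constants.

In \eqref{eq:pde}, compare the parts of degree $t\ge1$ in $\z$ of the coefficients of $\y^\gamma$. Writing $\mathbf e_i$ for the $i$-th unit vector, we get
\begin{equation}\label{eq:recurrence}
t\,g_{\gamma,t}=\sum_{i=1}^k\ \sum_{\substack{\beta\le\gamma\\1\le u\le t}}(\gamma_i-\beta_i+1)\,N_{i,\beta,u}\,g_{\gamma-\beta+\mathbf e_i,\,t-u}\ -\sum_{\substack{\beta\le\gamma,\ 0\le u\le t\\(\beta,u)\ne(0,0)}}(t-u)\,\Delta_{\beta,u}\,g_{\gamma-\beta,\,t-u}.
\end{equation}
Let $|\gamma|+t\le d$. Every $g_{\gamma',t'}$ on the right then has $|\gamma'|+t'\le d$. It also has either $t'<t$, or $t'=t$ and $|\gamma'|<|\gamma|$. So \eqref{eq:recurrence} is a recursion, and its initial values $g_{\gamma,0}$ are constants. Only coefficients with $|\beta|+u\le d$ occur in it.

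Create one vertex for each pair $(\gamma,t)$ with $|\gamma|+t\le d$. Their number is
\[
\nu=\binom{d+k+1}{k+1}\le(d+1)^{r+2}.
\]
Join the source to $(\gamma,0)$ by an edge labelled $g_{\gamma,0}$. For $t\ge1$, divide \eqref{eq:recurrence} by $t$. The right side has at most $(k+1)\nu$ terms. For each term involving $g_{\gamma',t'}$, insert a branching program for its coefficient, running from $(\gamma',t')$ to $(\gamma,t)$. The resulting graph is acyclic, and by induction the vertex $(\gamma,t)$ computes $g_{\gamma,t}$.

Since $f$ is homogeneous, it is the degree $d$ part of $g=f(p+\x)$. That is,
\[
f=\sum_{|\gamma|+t=d}\y^\gamma g_{\gamma,t}.
\]
So we finish by joining each $(\gamma,t)$ with $|\gamma|+t=d$ to the sink by a path computing $\y^\gamma$. The total number of vertices is at most
\[
2+(d+1)\nu+(r+2)\,\nu^2d\rho\ \le\ (r+3)(s+1)(d+1)^{4r+6},
\]
which proves the bound on $\abpw(f)$.

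For the last statement, homogenize the polynomial and its approximations to degree $d$ with a new variable $x_0$. The result is a degeneration of $P^{[d]}_{r,0}$. Build the branching program above and set $x_0=1$.
\end{proof}

\end{document}
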